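\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SU}{SU}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\HS}{\mathrm{HS}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The dimension threshold for product sets in $\SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $n\geq 22$, we show that the product of two Borel subsets of $\SU(n)$ of Hausdorff codimension less than $n-\frac32$ has positive Haar measure, and that this fails at codimension $n-\frac32$. The proof rests on weighted restriction estimates for the cones of Hermitian matrices of rank one and two.
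\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $G=\SU(n)$, and let $N=n^2-1$ be its dimension. The \emph{codimension} of a set $A\subseteq G$ is $\codim A=N-\dim A$, where $\dim$ is Hausdorff dimension. Let $\kappa_n$ be the largest number such that, for all Borel sets $A,B\subseteq G$,
\[ \codim A<\kappa_n \text{ and } \codim B<\kappa_n \quad\Longrightarrow\quad |AB|>0. \]
Here $AB=\{gg' : g\in A,\ g'\in B\}$, and $|\cdot|$ is Haar measure. On a torus the corresponding number is zero, because two sets of full dimension can have a null sumset. We determine $\kappa_n$ for all but finitely many $n$.

\begin{theorem}\label{main}
If $n\geq22$, then $\kappa_n=n-\frac32$. For every $n\geq3$,
\[ n-\tfrac72\leq\kappa_n\leq n-\tfrac32. \]
\end{theorem}

Both halves of this theorem have versions for sets of different dimensions. We say that a measure $\mu$ on $G$ \emph{has codimension $a$} if $\mu(B_r)\leq r^{N-a}$ for every ball $B_r$ of radius $r\leq1$.

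\begin{theorem}\label{convolution}
Let $\mu$ and $\nu$ be measures on $\SU(n)$ of codimensions $a,b\geq0$. Suppose that either
\begin{equation}\label{sharprange} a+b<2n-3 \quad\text{and}\quad \min\{a,b\}\geq20, \end{equation}
or
\begin{equation}\label{fullrange} a+b<2n-7. \end{equation}
Then $\mu\ast\nu$ has a density in $L^2(G)$.
\end{theorem}

\begin{theorem}\label{example}
Let $n\geq3$, and let $a,b\geq1$ satisfy $a+b=2n-3$. There are compact sets $A,B\subseteq\SU(n)$ with $\codim A\leq a$, $\codim B\leq b$ and $|AB|=0$. If $a=b$, one can take $B=A^{-1}$.
\end{theorem}

As far as we know, the bounds available until now were a factor of two apart:
\begin{equation}\label{known} \frac{n-1}{2}\leq\kappa_n\leq n-1. \end{equation}
The lower bound comes from the Fourier series method with which de Saxc\'e \cite{saxce} proved a dimension gap in compact semisimple groups. This is a continuous form of the quasirandomness argument of Gowers \cite{gowers} and Babai, Nikolov, and Pyber \cite{bnp}, and we recall it in Section~\ref{positive}. The upper bound comes from the subgroup $H=\mathrm{S}(\mathrm{U}(1)\times\mathrm{U}(n-1))$, of codimension $2n-2$, by taking $A$ to be a union of left cosets and $B$ a union of right cosets. Later work of Lindenstrauss and de Saxc\'e \cite{lindenstrauss} and de Saxc\'e \cite{saxce2} ruled out dense Borel subgroups of intermediate dimension, but it does not locate the threshold.

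For sets of small positive measure, the minimal doubling constant is governed by the largest proper subgroup \cite{machado}, which might lead one to expect $\kappa_n=n-1$. By Theorem~\ref{main}, neither end of \eqref{known} is correct when $n\geq7$. The exact value of $\kappa_n$ for $n\leq21$ remains open.

\subsection{Description of the approach}
We expand $\mu\ast\nu$ in a Fourier series and sort the representations by their frequency $R$. The quasirandomness argument handles those of dimension $\gtrsim R^{2n-3}$. Up to duality, the remaining ones have coadjoint orbits near the cone of positive semidefinite matrices of rank one or two. We bound their contribution by Euclidean estimates for functions with Fourier support near these cones. Low-dimensional representations are also treated separately in work on product mixing \cite{eklm,ekl}, and \cite{ekl} compares them with matrices of low rank over finite fields.

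The rank two cone fibres into pieces that project onto products of $n-2$ paraboloids in $\R^5$. We apply a weighted form of refined decoupling, following Carbery, Iliopoulou, and Wang \cite{ciw}, to each factor in turn. The saving is proportional to the codimension $a$, while the exponent of the loss does not depend on $n$.

For the rank one cone we use a Whitney decomposition into transversal pairs \cite{tvv}, as in Erdo\u{g}an's proof \cite{erdogan} of Wolff's theorem on circular means \cite{wolff}. The bilinear estimate available here is too weak on its own. However, the product of two transversal pieces has Fourier support near the rank two cone, and the saving from that cone cancels the loss once $a\geq20$. Weighted restriction estimates for general quadratic manifolds can be found in \cite{clmp}.

The sets in Theorem~\ref{example} are analogues, on the sphere $S^{2n-1}$, of the train track examples for the distance problem \cite{katztao,giow}.

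\subsection{Connection to distance sets}
At least one small value of $n$ involves a different difficulty. The group $\SU(4)$ acts on $S^5$ through $\mathrm{SO}(6)$. Given $X,Y\subseteq S^5$ and $e\in S^5$, put $A=\{g: g^{-1}e\in X\}$ and $B=\{g: ge\in Y\}$. If $g\in AB$, then $|ge-e|$ is a distance between a point of $X$ and a point of $Y$. Thus $\kappa_4=\frac52$ would imply Falconer's distance conjecture on $S^5$. The Euclidean conjecture is the subject of the recent preprint \cite{openai}, which we do not use.

\subsection{Notation}
Throughout, $n\geq3$. Implicit constants may depend on $n$, $a$, $b$ and $\epsilon$. We write $U\lessapprox V$ if $U\leq C_\epsilon R^\epsilon V$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O_m(R^{-m})$ for every $m$. The mass of a measure $w$ is $\|w\|$, and the \emph{spectrum} of a function is the support of its Fourier transform.

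Given a tiling of $\R^k$ by cubes $Q$ of side $\rho$, we let $\varphi_Q$ be rescaled translates of a fixed Schwartz function, with $|\varphi_Q|\geq1$ on $Q$ and with spectrum in $B(0,\rho^{-1})$. Thus $\sum_Q|\varphi_Q|^2\lesssim1$. Let $\zeta_\rho(x)=\rho^{-k}(1+|x|/\rho)^{-2k}$. If $F$ has spectrum in a ball of radius $O(\rho^{-1})$, then
\begin{equation}\label{constancy} |F|^2\lesssim|F|^2\ast\zeta_\rho. \end{equation}
A measure $w$ on $\R^k$ has codimension $a$ if $w(B_r)\leq r^{k-a}$ for $r\leq1$. In that case $w\ast\zeta_\rho\lesssim\rho^{-a}$ for $\rho\leq1$.

Let $\Hm\cong\R^{n^2}$ be the space of Hermitian $n\times n$ matrices, with $\langle X,\xi\rangle=\tr(X\xi)$ and $\widehat w(\xi)=\int e^{-i\langle X,\xi\rangle}\,dw(X)$. Let $\Hm_0$ be the subspace of trace zero. For $R\geq1$, let $\Gamma_m(R)\subseteq\Hm$ be the $C$-neighbourhood of the set of rank $m$ matrices whose nonzero eigenvalues lie in $[R/C,CR]$. The constant $C$ is arbitrary but fixed, and we enlarge it a bounded number of times without comment. Finally, put
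\[ \gamma(a)=\min\left\{a,\frac{5a+8}{6}\right\},\qquad \eta(a)=\begin{cases}0 & a\geq20\\ 1 & a<20,\end{cases} \]
so that
\begin{equation}\label{numerology} \gamma(a)\leq a-2+2\eta(a). \end{equation}

\subsection{Outline}
Section~\ref{euclidean} contains the estimates for the two cones, and Section~\ref{conversion} turns them into bounds for Fourier coefficients on $G$. Theorem~\ref{convolution} and the lower bounds in Theorem~\ref{main} are deduced in Section~\ref{positive}. Section~\ref{sharpness}, which is independent of the others, proves Theorem~\ref{example} and hence the upper bound.

\section{Weighted bounds for cones of matrices}\label{euclidean}

\subsection{Rank two matrices via refined decoupling}
Cover the $O(R^{-1})$-neighbourhood of the paraboloid $\{(y,|y|^2):|y|\leq1\}\subseteq\R^5$ by boundedly overlapping tangent boxes $\vartheta$ of dimensions $\sim R^{-1/2}\times\dots\times R^{-1/2}\times R^{-1}$. For each $\vartheta$, tile $\R^5$ by translates $T$ of the dual box $T_\vartheta$, which is centred at the origin. Let $T^*$ be the concentric dilate of $T$ by the factor $R^\delta$.

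We use the refined decoupling inequality of Guth, Iosevich, Ou, and Wang \cite[Theorem~4.2]{giow}, whose critical exponent in $\R^5$ is $p=3$. Let $0<\delta\ll\epsilon$. Let $\mathbb W$ be a family of tubes $T$, and suppose that each $f_T$ has spectrum in a bounded dilate of the corresponding $\vartheta$, decays rapidly outside $T^*$, and has $\|f_T\|_3\sim\beta$. Let $Y$ be a union of $R^{1/2}$-cubes inside a cube of side $R$, each meeting at most $M$ of the tubes $T^*$. Then
\begin{equation}\label{refined} \Big\|\sum_{T\in\mathbb W}f_T\Big\|_{L^3(Y)}\lesssim R^\epsilon M^{1/6}|\mathbb W|^{1/3}\beta. \end{equation}
The next lemma is a variant of the main inequality of \cite{ciw}, in a form that can be iterated.

\begin{lemma}\label{weighted}
Given $\epsilon>0$ and $R\geq1$, there are probability measures $\omega_\vartheta$ on $\R^5$ with the following property. If $f=\sum_\vartheta f_\vartheta$, where $f_\vartheta\in L^2$ has spectrum in $\vartheta$, and if $W\geq0$ is bounded, then
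\[ \int|f|^2W\lesssim R^\epsilon\sum_\vartheta\int|f_\vartheta|^2\left(W^3\ast\omega_\vartheta\right)^{1/3}, \]
up to a negligible multiple of $\|W\|_\infty\sum_\vartheta\|f_\vartheta\|_2^2$.
\end{lemma}

\begin{proof}
It is enough to bound the integral over one cube of side $R$, since we can then apply the result to the functions $\varphi_Qf_\vartheta$ and sum over $Q$. Normalise so that $\|W\|_\infty=\sum\|f_\vartheta\|_2^2=1$, and fix a large number $m$.

Write $f_\vartheta=\sum_Tf_T$ with $f_T=\psi_Tf_\vartheta$, where $\{\psi_T\}$ is a Schwartz partition of unity adapted to the tiling, with spectrum in the box dual to $T_\vartheta$. With an error $O(R^{C-m})$, we may discard the tubes for which $T^*$ misses the cube, and those with $\|f_T\|_3\leq R^{-m}$. Put
\[ v_T=R^{-m}+\frac1{|T|}\int_{2T^*}W^3. \]
The remaining tubes form $O((\log R)^2)$ families $\mathbb W$, on each of which $\|f_T\|_3\sim\beta$ and $v_T\sim v$.

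Fix such a family. For dyadic $M\geq1$, let $Y_M$ be the union of the $R^{1/2}$-cubes meeting $\sim M$ of the tubes $T^*$. The cubes meeting none of them make a negligible contribution. By double counting, $\int_{Y_M}W^3\lesssim M^{-1}|\mathbb W||T|v$. H\"older's inequality and \eqref{refined} give
\[ \int_{Y_M}\Big|\sum_{T\in\mathbb W}f_T\Big|^2W\lesssim R^{2\epsilon}|\mathbb W|\beta^2|T|^{1/3}v^{1/3}\lesssim R^{2\epsilon}\sum_{T\in\mathbb W}v_T^{1/3}\|f_T\|_2^2, \]
where the last step is Bernstein's inequality $\|f_T\|_3^2\lesssim|T|^{-1/3}\|f_T\|_2^2$.

Let $\omega_\vartheta$ be normalised Lebesgue measure on $3T_\vartheta^*$. Then $v_T\lesssim R^{-m}+R^{5\delta}W^3\ast\omega_\vartheta$ at every point of $T^*$. Since $\sum_T|\psi_T|^2\lesssim1$, the lemma follows on summing over $M$ and $\mathbb W$ and renaming $\epsilon$.
\end{proof}

\begin{theorem}\label{ranktwo}
If $w$ is a measure on $\Hm$ of codimension $a$, and $F\in L^2(\Hm)$ has spectrum in $\Gamma_2(R)$, then
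\[ \int|F|^2\,dw\lessapprox R^{\gamma(a)}\|F\|_2^2. \]
\end{theorem}

\begin{proof}
By \eqref{constancy}, we can replace $w$ by the function $W=w\ast\zeta_{1/R}$. It satisfies
\begin{equation}\label{twoscales} W\lesssim R^a,\qquad W\ast\zeta_{R^{-1/2}}\lesssim R^{a/2}. \end{equation}
This gives the exponent $a$. For the other exponent we may assume that $R$ is large.

The principal $2\times2$ minors of a rank two matrix add up to the product of its nonzero eigenvalues. After splitting the spectrum into $O(1)$ parts and permuting coordinates, we may therefore assume that the upper left $2\times2$ block $\alpha$ of each $\xi$ in the spectrum has both eigenvalues $\sim R$. The Schur complement of this block vanishes for a matrix of rank two. Hence, with $y_i=(\xi_{i1},\xi_{i2})\in\C^2$,
\begin{equation}\label{schur} \xi_{ii}=y_i\alpha^{-1}y_i^*+O(1),\qquad 3\leq i\leq n. \end{equation}

We first freeze $\alpha$. Write $F=\sum_\alpha F_\alpha$ by restricting the block to unit cubes in $\R^4$. Consider a slice of $\Hm$ on which only the upper left block varies, and a unit cube $Q$ in this slice. By H\"older's inequality, Bernstein's inequality and orthogonality on the slice,
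\[ \int_Q|F|^2W\leq\|W\|_{L^3(Q)}\|\varphi_QF\|_3^2\lesssim R^{4/3}\|W\|_{L^3(Q)}\sum_\alpha\|\varphi_QF_\alpha\|_2^2. \]
Jensen's inequality gives $\sum_Q\|W\|_{L^3(Q)}|\varphi_Q|^2\lesssim(W^3\ast\omega_0)^{1/3}$, where $\omega_0$ is the measure with density $\zeta_1$ on the space of blocks. Integrating over the slices, we obtain
\begin{equation}\label{frozen} \int|F|^2W\lesssim R^{4/3}\sum_\alpha\int|F_\alpha|^2\left(W^3\ast\omega_0\right)^{1/3}. \end{equation}

Now fix $\alpha$. By \eqref{schur}, the linear map
\[ (y_i,\xi_{ii})\mapsto\left((CR)^{-1/2}y_i\alpha^{-1/2},\,(CR)^{-1}\xi_{ii}\right) \]
takes the spectrum of $F_\alpha$ into the $O(R^{-1})$-neighbourhood of the paraboloid in $\R^5$. So Lemma~\ref{weighted} applies on every slice on which only $X_{i1}$, $X_{i2}$ and $X_{ii}$ vary. It splits the function by restricting $y_i$ to cubes of side $R^{1/2}$, and it convolves the third power of the weight with a probability measure that does not depend on the slice. The pieces still satisfy \eqref{schur}, so we can do this for $i=3,\dots,n$ in turn. Up to a negligible multiple of $\|F\|_2^2$, the bound \eqref{frozen} becomes
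\[ \int|F|^2W\lessapprox R^{4/3}\sum_\tau\int|F_\tau|^2\left(W^3\ast\omega_\tau\right)^{1/3}. \]
Here $\|\omega_\tau\|\lesssim1$, and the $F_\tau$ are the Fourier restrictions of $F$ to disjoint sets on which $\alpha$ varies by $O(1)$ and every $y_i$ varies by $O(R^{1/2})$.

Since $\xi_{ij}=y_i\alpha^{-1}y_j^*+O(1)$ for all $i,j\geq3$, each of these sets has diameter $O(R^{1/2})$. By \eqref{constancy}, Jensen's inequality and \eqref{twoscales},
\[ \int|F_\tau|^2\left(W^3\ast\omega_\tau\right)^{1/3}\lesssim\left\|W^3\ast\zeta_{R^{-1/2}}\right\|_\infty^{1/3}\|F_\tau\|_2^2\lesssim R^{5a/6}\|F_\tau\|_2^2. \]
Summing over $\tau$ gives the exponent $\frac43+\frac{5a}6$.
\end{proof}

\subsection{Rank one matrices via bilinear restriction}
Here the ball condition is replaced by a condition adapted to the symmetries of the cone.

\begin{definition}
For a unit vector $e\in\C^n$ and $0<\theta\leq1$, let
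\[ D=\theta ee^*+(I-ee^*),\qquad L(X)=DXD. \]
An \emph{$(r,\theta)$-plate} is a translate of $L(B(0,r))$, for some $e$. A measure $w$ on $\Hm$ is \emph{$a$-admissible} if $w(\Pi)\leq(r\theta)^{-a}|\Pi|$ for every $(r,\theta)$-plate $\Pi$ with $0<r,\theta\leq1$.
\end{definition}

The map $L$ is a self-adjoint contraction of $\Hm$. A plate has one semi-axis of length $r\theta^2$, in the direction $ee^*$, together with $2n-2$ of length $r\theta$ and $(n-1)^2$ of length $r$. Its volume is therefore
\begin{equation}\label{volume} |\Pi|\sim\theta^{1-(n-1)^2}(r\theta)^{n^2}. \end{equation}

\begin{theorem}\label{rankone}
If $w$ is $a$-admissible, and $F\in L^2(\Hm)$ has spectrum in $\Gamma_1(R)$, then
\[ \int|F|^2\,dw\lessapprox R^{\frac a2+\eta(a)}\|F\|_2^2. \]
\end{theorem}

\begin{proof}
Write each $\xi\in\Gamma_1(R)$ as $Rzz^*+O(1)$, where $z\in\C^n$ depends measurably on $\xi$ and $|z|\sim1$. After splitting the spectrum into $n$ parts, we may assume that $|z_1|\sim1$. For a dyadic cube $\tau\subseteq\C^{n-1}$, let $F_\tau$ be the Fourier restriction of $F$ to the set where $(z_2,\dots,z_n)/z_1\in\tau$. A Whitney decomposition gives
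\[ F^2=\sum_\theta\sum_{(\tau,\tau')}F_\tau F_{\tau'}. \]
Here $\theta\in[R^{-1/2},1]$ is dyadic, and $\tau,\tau'$ are cubes of side $\theta$ at distance $O(\theta)$. Their distance is $\sim\theta$, except possibly for the smallest $\theta$. Each cube lies in $O(1)$ pairs, so it suffices to prove that
\begin{equation}\label{pair} \int|F_\tau F_{\tau'}|\,dw\lessapprox R^{\frac a2+\eta(a)}\|F_\tau\|_2\|F_{\tau'}\|_2. \end{equation}

Define $D$ and $L$ using this $\theta$ and the unit vector $e$ in the direction $(1,y_\tau)$, where $y_\tau$ is the centre of $\tau$. Put
\[ \Lambda=R\theta^2,\qquad F_1=F_\tau\circ L,\qquad F_2=F_{\tau'}\circ L,\qquad w_L(\cdot)=\frac{w(L\,\cdot)}{\det L}. \]
By admissibility, a constant multiple of $\theta^aw_L$ has codimension $a$. The frequencies of $F_1$ and $F_2$ have the form $\Lambda uu^*+O(1)$ and $\Lambda u'u'^*+O(1)$, where $u=Dz/\theta$ and $u'=Dz'/\theta$ have length $\sim1$.

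We claim that for every unit cube $Q$, the function $\varphi_Q^2F_1F_2$ has spectrum in $\Gamma_2(\Lambda)$, and
\begin{equation}\label{bilinear} \|\varphi_Q^2F_1F_2\|_2\lesssim\Lambda\|\varphi_QF_1\|_2\|\varphi_QF_2\|_2. \end{equation}
For the smallest $\theta$ this is clear, since $\Lambda\sim1$ and the spectra are bounded. Otherwise $|z\wedge z'|\gtrsim\theta$. The least singular value of $\wedge^2D$ is $\theta$, so $|u\wedge u'|\gtrsim1$. The $n\times2$ matrix $U=(u,u')$ thus has singular values $\sim1$, and a sum of two frequencies is $\Lambda UU^*+O(1)\in\Gamma_2(\Lambda)$.

Suppose that $U_0$ arises from another representation of the same sum, so that $UU^*=U_0U_0^*+O(\Lambda^{-1})$. Multiplying on the right by $U(U^*U)^{-1}$ shows that $U=U_0V+O(\Lambda^{-1})$ for a bounded $2\times2$ matrix $V$. Substituting back gives $VV^*=I+O(\Lambda^{-1})$. Given the sum, the first frequency is therefore within $O(1)$ of
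\[ \left\{\Lambda U_0vv^*U_0^*: v\in\C^2,\ |v|=1\right\}. \]
This is an $O(\Lambda)$-Lipschitz image of a two-dimensional sphere, so its $O(1)$-neighbourhood has volume $O(\Lambda^2)$. Now \eqref{bilinear} follows from Plancherel's theorem and Cauchy--Schwarz.

By Theorem~\ref{ranktwo} and the claim,
\begin{align*}
\int_Q|F_1F_2|\,dw_L&\leq w_L(Q)^{1/2}\,\|\varphi_Q^2F_1F_2\|_{L^2(w_L)}\\
&\lessapprox\theta^{-a}\Lambda^{1+\frac{\gamma(a)}2}\|\varphi_QF_1\|_2\|\varphi_QF_2\|_2.
\end{align*}
We have $\theta^{-a}=(R/\Lambda)^{a/2}$, so by \eqref{numerology} the constant is at most $R^{a/2}\Lambda^{\eta(a)}$. Summing over $Q$ and undoing the change of variables proves \eqref{pair}.
\end{proof}

We will use both theorems in dual form. If $w$ is finite and $|h|\leq1$, then
\begin{align}
\label{dualtwo} \int_{\Gamma_2(R)}|\widehat{hw}|^2&\lessapprox R^{\gamma(a)}\|w\| &&\text{if $w$ has codimension $a$,}\\
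\label{dualone} \int_{\Gamma_1(R)}|\widehat{hw}|^2&\lessapprox R^{\frac a2+\eta(a)}\|w\| &&\text{if $w$ is $a$-admissible.}
\end{align}

\section{Converting cone estimates to bounds for Fourier coefficients}\label{conversion}
Index the irreducible representations $\pi_\lambda$ of $G$ by integers $\lambda_1\geq\dots\geq\lambda_n=0$. Let $\chi_\lambda$ be the character of $\pi_\lambda$ and $d_\lambda$ its dimension. For a measure $\mu$, put $\widehat\mu(\lambda)=\int\pi_\lambda\,d\mu$ and
\[ E_\mu(\lambda)=d_\lambda\|\widehat\mu(\lambda)\|_{\HS}^2=d_\lambda\iint\chi_\lambda(g'^{-1}g)\,d\mu(g)\,d\mu(g'). \]
We abbreviate $(\ell,0,\dots,0)$ to $\ell$. The representation $\pi_\ell$ is the $\ell$th symmetric power of $\C^n$, and we regard it also as a representation of $\mathrm U(n)$.

\begin{proposition}\label{coefficients}
Let $\mu$ be a measure on $G$ of codimension $a$, and let $R\geq1$. Then
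\begin{equation}\label{energy} \sum_{\lambda_1<2R}E_\mu(\lambda)\lesssim R^a. \end{equation}
If $1\leq S\leq R$ and $\mathcal F_1=\{\lambda:R\leq\lambda_1<2R,\ \lambda_2<2S\}$, then
\begin{equation}\label{onerow}
\max_{\mathcal F_1}E_\mu\lessapprox(RS)^{\frac a2}R^{\eta(a)},\qquad \sum_{\mathcal F_1}E_\mu\lessapprox(RS)^{\frac a2}\left(\frac RS\right)^{\frac12}R^{\eta(a)}.
\end{equation}
If $a\geq20$ and $\mathcal F_2=\{\lambda:R/n\leq\lambda_2\leq\lambda_1<2R,\ \lambda_3\leq R^{1/2}\}$, then
\begin{equation}\label{tworow} \sum_{\mathcal F_2}E_\mu\lessapprox R^{a-\frac12}. \end{equation}
\end{proposition}

We begin with the symmetric powers. These correspond exactly to the rank one cone under the Cayley transform, by an instance of the oscillator representation \cite{kashiwara} that we verify directly. Below, $c>0$ is a small constant depending on $n$.

\begin{lemma}\label{symmetric}
Let $1\leq S\leq R$. Suppose that $\mu$ has codimension $a$ and is supported in a ball of radius $c/S$, and let $|h|\leq1$. If $J\subseteq[R,3R]$ is an interval, then
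\[ \sum_{\ell\in J}\|\widehat{h\mu}(\ell)\|_{\HS}^2\lessapprox R^{1-n}S^{1-(n-1)^2}\cdot(RS)^{\frac a2}\left(\frac RS\right)^{\frac12}R^{\eta(a)}\|\mu\|. \]
The factor $(R/S)^{1/2}$ can be omitted if $J$ has length at most $S$.
\end{lemma}

\begin{proof}
After a translation, the ball is centred at $I$. Near $I$ we give $\mathrm U(n)$ the coordinate $X\in\Hm$ defined by $iX=(I-g)(I+g)^{-1}$. Let $w$ be a measure on $\mathrm U(n)$ supported in $\{|X|\leq1/S\}$, and suppose that $w$ is $s$-admissible in this coordinate. We first show that, for $|h|\leq1$,
\begin{equation}\label{unitary} \sum_{R\leq\ell\leq3R}\Big\|\int\pi_\ell\,h\,dw\Big\|_{\HS}^2\lessapprox R^{1-n}S^{-(n-1)^2}(RS)^{\frac s2}R^{\eta(s)}\|w\|. \end{equation}

For $z\in\C^n$, let
\[ e_g(z)=\det(I+g)^{-1}\exp\left(-z^*\mathcal C(g)z\right),\qquad \mathcal C(g)=(I-g)(I+g)^{-1}. \]
If $g$ is unitary and $|t|<1$, then $e_{tg}$ is a Schwartz function depending holomorphically on $t$. We have
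\[ \mathcal C(g)+\mathcal C(g')^*=2(I+g'^*)^{-1}(I-g'^*g)(I+g)^{-1}, \]
so for unitary $g,g'$ a Gaussian integral gives
\begin{equation}\label{gaussian} \langle e_{tg},e_{t'g'}\rangle=\frac{(\pi/2)^n}{\det(I-t\overline{t'}g'^{-1}g)}=\left(\frac\pi2\right)^n\sum_{\ell\geq0}(t\overline{t'})^\ell\chi_\ell(g'^{-1}g). \end{equation}
Let $H=-\sum_j\partial_{z_j}\partial_{\bar z_j}+|z|^2$ be the harmonic oscillator, and let $P_\ell$ be its projection for the eigenvalue $2\ell+n$. Writing $\mathcal C=\mathcal C(tg)$ and differentiating,
\[ He_{tg}=\left(\tr\mathcal C+z^*(I-\mathcal C^2)z\right)e_{tg}=(2t\partial_t+n)e_{tg}. \]
Hence $P_\ell e_{tg}$ is the term of degree $\ell$ in the Taylor series of $e_{tg}$. The kernel of $P_\ell$ is a Schwartz function, and $e_{tg}\to e_g$ boundedly as $t\uparrow1$. Therefore \eqref{gaussian} implies $\langle P_\ell e_g,P_\ell e_{g'}\rangle=(\pi/2)^n\chi_\ell(g'^{-1}g)$, and so
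\[ \left(\frac\pi2\right)^n\Big\|\int\pi_\ell\,h\,dw\Big\|_{\HS}^2=\|P_\ell u\|_2^2,\qquad u(z)=\int e_g(z)\,h\,dw=\widehat{h_1w}(zz^*). \]
The last Fourier transform is the Euclidean one, and $h_1=h/\det(I+g)$ is bounded by $1$.

Note that $|\partial^\beta u(z)|\lesssim_\beta(1+|z|)^{|\beta|}\|w\|$. Use smooth cutoffs to write $u=u_0+u_1+u_2$, supported respectively where $|z|^2\lesssim R^{1-\epsilon}$, where $R^{1-\epsilon}\lesssim|z|^2\lesssim R^{1+\epsilon}$, and where $|z|^2\gtrsim R^{1+\epsilon}$. Let $m$ be a large integer and $\ell\sim R$. Since $|z|^{2m}H^{-m}$ is bounded on $L^2$,
\[ \|P_\ell u_0\|_2+\|P_\ell u_2\|_2\lesssim R^{-m}\|H^mu_0\|_2+R^m\left\||z|^{-2m}u_2\right\|_2\lesssim R^{n-\epsilon m}\|w\|. \]
By Bessel's inequality, it remains to estimate $\int_{|z|^2\sim R'}|u|^2$ for dyadic $R'$ with $R^{1-\epsilon}\lesssim R'\lesssim R^{1+\epsilon}$.

Let $w_S$ be the image of $w$ under $X\mapsto SX$. It is supported in the unit ball, $S^{n^2-s}w_S$ is $s$-admissible, and $u(z)=\widehat{h_2w_S}(zz^*/S)$ with $|h_2|\leq1$. Put $\Lambda=\max\{1,R'/S\}$. The map $z\mapsto zz^*/S$ sends $\{|z|^2\sim R'\}$ into $\Gamma_1(\Lambda)$, and the preimage of a unit ball has volume $O(R'^n\Lambda^{1-2n})$. Derivatives of $\widehat{h_2w_S}$ are again transforms of bounded multiples of $w_S$. So Sobolev's inequality on unit balls and \eqref{dualone} give
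\begin{align*}
\int_{|z|^2\sim R'}|u|^2&\lesssim R'^n\Lambda^{1-2n}\sum_{|\beta|\leq n^2}\int_{\Gamma_1(\Lambda)}|\partial^\beta\widehat{h_2w_S}|^2\\
&\lessapprox R'^n\Lambda^{1-2n}S^{s-n^2}\Lambda^{\frac s2+\eta(s)}\|w\|.
\end{align*}
As $\Lambda$ equals $R/S$ up to a factor $R^{O(\epsilon)}$, this proves \eqref{unitary}.

For the first assertion of the lemma, take $w=\mu$. It is carried by the hypersurface $\Phi(X)=\tr\arctan X=0$. An $(r,\theta)$-plate $\Pi$ lies within $O(r\theta)$ of a disc of radius $r$ and dimension $(n-1)^2$, and this disc contains the direction $I-ee^*$. If $\Pi$ meets the support of $\mu$, the derivative of $\Phi$ in this direction is
\[ \tr\left((I+X^2)^{-1}(I-ee^*)\right)\sim1 \]
on $\Pi$. It follows that $\Pi\cap\{\Phi=0\}$ is covered by $O(\theta^{1-(n-1)^2})$ balls of radius $r\theta$. Each has mass $O((r\theta)^{n^2-1-a})$. By \eqref{volume}, a constant multiple of $\mu$ is $(a+1)$-admissible, and \eqref{unitary} with $s=a+1$ is the required bound.

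Now suppose that $J$ has length at most $S$, and fix $\ell_0\in J$. Let $w$ be the image of $\mu\times dt|_{[-c/S,c/S]}$ under $(g,t)\mapsto e^{it}g$, and extend $h$ by $h(e^{it}g)=e^{-i\ell_0t}h(g)$. Since $\pi_\ell(e^{it}g)=e^{i\ell t}\pi_\ell(g)$, for $\ell\in J$ we have
\begin{equation}\label{thicken} \|\widehat{h\mu}(\ell)\|_{\HS}\sim S\,\Big\|\int\pi_\ell\,h\,dw\Big\|_{\HS},\qquad \|w\|\sim S^{-1}\|\mu\|. \end{equation}
Along a curve $t\mapsto e^{it}g$ we have $X'(t)=-\frac12(I+X^2)$, so $|\langle X'(t),ee^*\rangle|\geq\frac12$. Such a curve therefore spends time $O(r\theta^2)$ in $\Pi$. The points $g$ whose curves meet $\Pi$ lie in a Lipschitz image of a subset of $\Pi$, and hence in $O(\theta^{-(n-1)^2})$ balls of radius $r\theta$. Thus
\[ w(\Pi)\lesssim r\theta^2\cdot\theta^{-(n-1)^2}(r\theta)^{n^2-1-a}\sim(r\theta)^{-a}|\Pi|. \]
The second assertion follows from \eqref{thicken} and \eqref{unitary} with $s=a$.
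\end{proof}

To reach the other representations we transfer kernels from the Lie algebra to the group, as in \cite{dooley}.

\begin{proof}[Proof of Proposition~\ref{coefficients}]
Let $\xi_\lambda\in\Hm_0$ be the traceless part of the diagonal matrix with entries $\lambda_i+n-i$. Let $\sigma_\lambda$ be the invariant probability measure on its conjugation orbit. Kirillov's character formula \cite{kirillov} states that, for $X\in\Hm_0$ with eigenvalues $x_p$,
\[ j(X)\chi_\lambda(e^{iX})=d_\lambda\int e^{i\langle X,\xi\rangle}\,d\sigma_\lambda(\xi),\qquad j(X)=\prod_{p<q}\frac{\sin\frac12(x_p-x_q)}{\frac12(x_p-x_q)}. \]
Near the identity, Haar measure is a constant multiple of $j(X)^2\,dX$.

Fix a radial function $\psi\in C_c^\infty(\Hm_0)$, supported in $B(0,c/10)$, with $\widehat\psi>0$ everywhere. Given $S\geq1$ and a finite, compactly supported, conjugation invariant measure $\omega$ on $\Hm_0$, define a smooth central function supported near $I$ by
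\[ K(e^{iX})=\frac{\psi(SX)}{j(X)}\int e^{i\langle X,\xi\rangle}\,d\omega(\xi). \]
By Kirillov's formula and invariance, $d_\lambda^{-1}\int K\overline{\chi_\lambda}$ is a positive constant times $S^{-N}\int\widehat\psi((\xi_\lambda-\xi)/S)\,d\omega(\xi)$. Expanding $K$ in characters, we get, for any fixed $C$,
\begin{equation}\label{majorant} S^{-N}\sum_\lambda\omega(B(\xi_\lambda,CS))\,E_\mu(\lambda)\lesssim\iint K(g'^{-1}g)\,d\mu(g)\,d\mu(g'). \end{equation}
If $S=R$ and $\omega=\delta_0$, the right-hand side is $O(R^{a-N})$. This proves \eqref{energy}.

For the other bounds, partition $G$ into Borel sets $V\subseteq B(g_V,c/(2S))$ such that the balls $B_V=B(g_V,c/S)$ have bounded overlap. If $g\in V$ and $K(g'^{-1}g)\neq0$, then $g'\in B_V$. On $B_V\times B_V$ use the coordinates $g=g_Ve^{iX/S}$ and $g'=g_Ve^{iY/S}$. By the Baker--Campbell--Hausdorff formula,
\begin{equation}\label{bch} g'^{-1}g=e^{iZ/S},\qquad Z=X-Y+S^{-1}Z_1(X,Y), \end{equation}
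where $Z_1$ and its derivatives are $O(1)$ for $|X|,|Y|\leq2c$. Any function of $(X,Y)$ with such bounds equals, on $B_V\times B_V$, a Fourier series with uniformly rapidly decreasing coefficients. Each term of the series is a multiple of $h(g)\overline{h'(g')}$ with $|h|=|h'|=1$.

To prove \eqref{onerow}, take $\omega=\sum_{\ell\in J}d_\ell\sigma_\ell$ for an interval $J\subseteq[R,3R]$. Then
\[ K(g'^{-1}g)=\psi(Z)\sum_{\ell\in J}\chi_\ell(g'^{-1}g). \]
Expanding $\psi(Z)$ as above and using Cauchy--Schwarz, the right-hand side of \eqref{majorant} is
\[ \lesssim\sum_V\sup_{|h|\leq1}\sum_{\ell\in J}\big\|\widehat{h\mu|_{B_V}}(\ell)\big\|_{\HS}^2. \]
Suppose that $\lambda\in\mathcal F_1$ and $[\lambda_1,\lambda_1+S]\subseteq J$, and let $\ell\in[\lambda_1,\lambda_1+S]$. Then $|g\xi_\ell g^{-1}-\xi_\lambda|\lesssim S$ whenever $g$ moves the line $\C e_1$ by an angle at most $S/R$. These $g$ have measure $\sim(S/R)^{2n-2}$. Since $d_\ell\sim R^{n-1}$,
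\[ S^{-N}\omega(B(\xi_\lambda,CS))\gtrsim S^{1-N}R^{n-1}(S/R)^{2n-2}=R^{1-n}S^{1-(n-1)^2}. \]
Lemma~\ref{symmetric} now gives the first bound in \eqref{onerow} with $J=[\lambda_1,\lambda_1+S]$, and the second with $J=[R,3R]$.

To prove \eqref{tworow}, put $S=R^{1/2}$. Let $\Omega$ be the orthogonal projection of $\Gamma_2(S)$ to $\Hm_0$, and let $\omega$ be Lebesgue measure on $S\Omega$. If the constant defining $\Gamma_2(S)$ is large enough, then $B(\xi_\lambda,S)\subseteq S\Omega$ for all $\lambda\in\mathcal F_2$. So the left-hand side of \eqref{majorant} is $\gtrsim\sum_{\mathcal F_2}E_\mu$. Since $|\xi|\lesssim S$ on $\Omega$, \eqref{bch} gives
\[ K(g'^{-1}g)=S^N\int_\Omega e^{i\langle X-Y,\xi\rangle}\Psi_\xi(X,Y)\,d\xi, \]
where $\Psi_\xi$ and its derivatives in $X,Y$ are $O(1)$ uniformly in $\xi$. Let $w_V$ be the measure $\mu|_{B_V}$ in the coordinate $X$. Expanding $\Psi_\xi$, we obtain
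\[ \sum_{\mathcal F_2}E_\mu\lesssim S^N\sum_V\sup_{|h|\leq1}\int_\Omega|\widehat{hw_V}|^2. \]
Regard $w_V$ as a measure on $\Hm$ carried by $\Hm_0$. A constant multiple of $S^{N-a}w_V$ then has codimension $a+1$. The function $\widehat{hw_V}$ is constant in the direction $I$, so the integral over $\Omega$ is at most the integral over a slightly enlarged $\Gamma_2(S)$. By \eqref{dualtwo} and \eqref{numerology},
\[ \sum_{\mathcal F_2}E_\mu\lessapprox S^{a+\gamma(a+1)}\leq S^{2a-1}=R^{a-\frac12}. \qedhere \]
\end{proof}

\section{Positive measure of product sets}\label{positive}
By the Peter--Weyl theorem, $\mu\ast\nu$ has an $L^2$ density provided that
\begin{equation}\label{plancherel} \sum_\lambda d_\lambda\|\widehat\mu(\lambda)\widehat\nu(\lambda)\|_{\HS}^2\leq\sum_\lambda\frac{E_\mu(\lambda)E_\nu(\lambda)}{d_\lambda} \end{equation}
is finite. Weyl's dimension formula gives
\begin{equation}\label{weyl} d_\lambda\sim\prod_{i<j}(1+\lambda_i-\lambda_j). \end{equation}
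In particular $d_\lambda\gtrsim\lambda_1^{n-1}$, and then \eqref{energy} alone gives convergence for $a+b<n-1$. This is the lower bound in \eqref{known}.

\begin{proof}[Proof of Theorem~\ref{convolution}]
It suffices to show that the terms on the right of \eqref{plancherel} with $R\leq\lambda_1<2R$ contribute at most a fixed negative power of $R$. Each such $\lambda$ has a gap $\lambda_m-\lambda_{m+1}\geq R/n$. Passing to the dual representation replaces $m$ by $n-m$, and it preserves $\lambda_1$, $d_\lambda$, $E_\mu$ and $E_\nu$. So we may assume that $m\leq n/2$. By \eqref{weyl},
\begin{equation}\label{dimension} d_\lambda\gtrsim R^{m(n-m)}(1+\lambda_{m+1})^{n-m-1}. \end{equation}
The first factor comes from the pairs $i\leq m<j$. The second comes from the pair $(m+1,n)$, and from the pairs $(m+1,j)$ and $(j,n)$ with $m+1<j<n$.

Suppose that $m=1$. Sort the weights dyadically so that $1+\lambda_2\sim S$, where $1\leq S\leq R$. Use the first bound in \eqref{onerow} for $\mu$ and the second for $\nu$. Each $S$ contributes
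\[ \lessapprox\frac{(RS)^{\frac{a+b}2}(R/S)^{\frac12}R^{\eta(a)+\eta(b)}}{R^{n-1}S^{n-2}}=(RS)^{\frac{a+b-(2n-3)}2}R^{\eta(a)+\eta(b)}. \]
This is at most a negative power of $R$ under either \eqref{sharprange} or \eqref{fullrange}.

Suppose that $m\geq2$. Then $d_\lambda\gtrsim R^{2n-4}$, and \eqref{energy} bounds the contribution by $O(R^{a+b-(2n-4)})$. This settles the case \eqref{fullrange}.

Assume now that \eqref{sharprange} holds, which forces $n\geq22$. If $m\geq3$, or if $m=2$ and $\lambda_3>R^{1/2}$, then \eqref{dimension} gives $d_\lambda\gtrsim R^{2n-3}$. By \eqref{energy}, these weights contribute $O(R^{a+b-(2n-3)})$. All remaining weights lie in $\mathcal F_2$, and by \eqref{tworow} they contribute
\[ \lessapprox R^{a-\frac12}R^{b-\frac12}R^{-(2n-4)}=R^{a+b-(2n-3)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{main}]
Let $n\geq22$, and let $A$ and $B$ be Borel sets of codimension less than $n-\frac32$. Choose $a\in[20,n-\frac32)$ larger than both codimensions. By Frostman's lemma, there are nonzero measures $\mu$ and $\nu$ of codimension $a$ supported on compact subsets of $A$ and $B$. The nonzero measure $\mu\ast\nu$ is supported in $AB$, and it is absolutely continuous by Theorem~\ref{convolution}. Hence $|AB|>0$. The same argument with \eqref{fullrange} gives $\kappa_n\geq n-\frac72$ for every $n$.
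\end{proof}

\section{Sharpness of Theorem~\ref{convolution} when \texorpdfstring{$a+b=2n-3$}{a+b=2n-3}}\label{sharpness}
Let $\sigma$ be the uniform probability measure on $S^{2n-1}\subseteq\C^n$. The function $\varrho(x,y)=|1-y^*x|^{1/2}$ is a $\mathrm U(n)$-invariant metric on $S^{2n-1}$, and its balls of radius $r$ have measure $\sim r^{2n}$ \cite[Section~5.1]{rudin}. The ball centred at $x$ has width $O(r^2)$ in the direction $ix$, and width $O(r)$ in the other $2n-2$ tangent directions. The symbol $B_s$ continues to denote a Euclidean ball, and dimensions refer to the Euclidean metric.

\begin{proof}[Proof of Theorem~\ref{example}]
We first work at a single scale. Let $q$ be a large integer, and define
\[ r=\frac1q,\qquad a_q=a+\frac1{\sqrt{\log q}},\qquad \rho^{2n-2}=r^{2n-2-a_q}. \]
Since $1\leq a\leq2n-4$, we have $r\leq\rho$, and $\rho\to0$ as $q\to\infty$. Let $P_q$ be a set of unit vectors representing a maximal $\rho$-separated subset of $\mathbb{CP}^{n-1}$. Then $\#P_q\sim\rho^{-(2n-2)}$, and the Voronoi cell of $p\in P_q$ has normalised volume $m_p\sim\rho^{2n-2}$.

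Let $X_q$ be the union of the closed $\varrho$-balls of radius $r$ centred at the points $\zeta p$, where $p\in P_q$ and $\zeta^q=1$. On each ball take a continuous probability density of size $O(r^{-2n})$ supported there, and multiply it by $m_p/q$. Let $f_q$ be the sum of these functions. Then $f_q\sigma\to\sigma$ weakly as $q\to\infty$. Moreover,
\begin{equation}\label{frostman} \int_{B_s}f_q\,d\sigma\lesssim s^{2n-1-a_q},\qquad 0<s\leq1. \end{equation}
Indeed, if $s\geq r$, then $B_s$ meets balls belonging to $O((1+s/\rho)^{2n-2})$ points $p$, and $O(s/r)$ balls for each $p$. Its mass is therefore $O(s\max\{s,\rho\}^{2n-2})$, and $\rho^{2n-2}\leq s^{2n-2-a_q}$. If $s<r$, then $B_s$ meets $O(1)$ balls and its mass is $O(r^{2n-1-a_q}(s/r)^{2n-2})$. This is acceptable because $a_q\geq1$.

Next we intersect these sets along a sparse sequence. For a signed measure $\nu$, let $[\nu]_t=\sup s^{-t}|\nu(B_s)|$, the supremum being over all balls with $s\leq1$. If $\phi$ is continuous and $t<2n-1-a$, then
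\[ [\phi(f_q-1)\sigma]_t\to0\qquad\text{as }q\to\infty. \]
For small balls this follows from \eqref{frostman}. For the others it follows from weak convergence, which is uniform over balls because thin neighbourhoods of their boundaries have uniformly small $\sigma$-measure. We can therefore choose $q_1<q_2<\cdots$ inductively so that the measures $\nu_0=\sigma$ and $\nu_k=f_{q_1}\cdots f_{q_k}\sigma$ satisfy
\[ [\nu_k-\nu_{k-1}]_{2n-1-a-\frac1k}\leq2^{-k},\qquad \big|\|\nu_k\|-\|\nu_{k-1}\|\big|\leq4^{-k}. \]
A weak limit point $\nu$ is nonzero, is supported on the compact set $X=\bigcap_kX_{q_k}$, and has $[\nu]_t<\infty$ for all $t<2n-1-a$. Hence $\dim X\geq2n-1-a$.

At each step, any sufficiently large $q_k$ will do. So we can use the same sequence for the construction with $b$ in place of $a$. This gives sets $P_q'$ and a compact set $Y$ with $\dim Y\geq2n-1-b$. If $a=b$, take $Y=X$. Define
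\[ A=\{g\in G:ge_1\in X\},\qquad B=\{g\in G:g^{-1}e_1\in Y\}. \]
The map $g\mapsto ge_1$ is a smooth fibre bundle over $S^{2n-1}$, so $\codim A\leq a$ and $\codim B\leq b$.

If $g\in AB$, then $gy=x$ for some $x\in X$ and $y\in Y$. Let $q=q_k$. There are $p\in P_q$, $p'\in P'_q$ and $q$th roots of unity $\zeta,\zeta'$ with $\varrho(x,\zeta p)\leq r$ and $\varrho(y,\zeta'p')\leq r$. By invariance and the triangle inequality,
\[ \varrho\left(gp',\zeta\overline{\zeta'}p\right)\leq2r. \]
The number $\zeta\overline{\zeta'}$ takes only $q$ values. For each of these and each pair $(p,p')$, the condition defines a subset of $G$ of measure $O(r^{2n})$. Therefore
\[ |AB|\lesssim\#P_q\cdot\#P_q'\cdot q\,r^{2n}\sim r^{a_q+b_q-(2n-3)}=e^{-2\sqrt{\log q}}. \]
Letting $k\to\infty$ gives $|AB|=0$.
\end{proof}

Taking $a=b=n-\frac32$ shows that $\kappa_n\leq n-\frac32$, which completes the proof of Theorem~\ref{main}.

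\begin{thebibliography}{99}

\bibitem{bnp} L.~Babai, N.~Nikolov, and L.~Pyber, \emph{Product growth and mixing in finite groups}, Proceedings of the 19th ACM--SIAM Symposium on Discrete Algorithms, 2008.

\bibitem{clmp} Z.~Cao, J.~Li, C.~Miao, and Y.~Pang, \emph{Weighted $L^2$ restriction and comparison of nondegeneracy conditions for quadratic manifolds of arbitrary codimensions}, arXiv:2506.18657.

\bibitem{ciw} A.~Carbery, M.~Iliopoulou, and H.~Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, arXiv:2302.11877.

\bibitem{dooley} A.~H.~Dooley and N.~J.~Wildberger, \emph{Harmonic analysis and the global exponential map for compact Lie groups}, Funct. Anal. Appl. \textbf{27} (1993).

\bibitem{eklm} D.~Ellis, G.~Kindler, N.~Lifshitz, and D.~Minzer, \emph{Product mixing in compact Lie groups}, arXiv:2401.15456.

\bibitem{erdogan} M.~B.~Erdo\u{g}an, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. \textbf{11} (2004).

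\bibitem{ekl} S.~Evra, G.~Kindler, and N.~Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, arXiv:2404.00641.

\bibitem{gowers} W.~T.~Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. \textbf{17} (2008).

\bibitem{giow} L.~Guth, A.~Iosevich, Y.~Ou, and H.~Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020).

\bibitem{kashiwara} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978).

\bibitem{katztao} N.~H.~Katz and T.~Tao, \emph{Some connections between Falconer's distance set conjecture and sets of Furstenburg type}, New York J. Math. \textbf{7} (2001).

\bibitem{kirillov} A.~A.~Kirillov, \emph{Lectures on the orbit method}, Graduate Studies in Mathematics 64, American Mathematical Society, 2004.

\bibitem{lindenstrauss} E.~Lindenstrauss and N.~de Saxc\'e, \emph{Hausdorff dimension and subgroups of $\SU(2)$}, Israel J. Math. \textbf{209} (2015).

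\bibitem{machado} S.~Machado, \emph{Minimal doubling for small subsets in compact Lie groups}, arXiv:2401.14062.

\bibitem{openai} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{rudin} W.~Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem{saxce} N.~de Saxc\'e, \emph{Trou dimensionnel dans les groupes de Lie compacts semisimples via les s\'eries de Fourier}, J. Anal. Math. \textbf{120} (2013).

\bibitem{saxce2} N.~de Saxc\'e, \emph{Borelian subgroups of simple Lie groups}, Duke Math. J. \textbf{166} (2017).

\bibitem{tvv} T.~Tao, A.~Vargas, and L.~Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem{wolff} T.~Wolff, \emph{Decay of circular means of Fourier transforms of measures}, Internat. Math. Res. Notices (1999).

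\end{thebibliography}
\end{document}
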